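\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ocal}{\mathcal{O}}

\title{Amenability and extreme amenability of\\ Roelcke precompact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Roelcke precompact Polish group which is minimal, topologically simple and approximable by compact subgroups is compact, non-archimedean or extremely amenable. We also prove that an amenable Roelcke precompact Polish group which carries a suitable bi-invariant length metric has its Bohr compactification as universal minimal flow. Both results come from a study of measure preserving actions which requires no amenability, no concentration of measure and no Ramsey theorem. They give a positive answer to the unique ergodicity problem for these groups, apart from the non-archimedean ones.
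\end{abstract}

\bigskip
\noindent{\bf A.M.S. Classification.} 22F50, 37B05, 37A15, 43A07.

\section{Introduction}

A topological group is amenable if each of its flows (continuous actions on non-empty compact spaces) has an invariant probability measure. It is extremely amenable if each flow has a fixed point. Gromov and Milman \cite{GM} proved that the unitary group is extremely amenable. The same holds for the automorphism group of a standard probability space \cite{GP} and for the isometry group of the Urysohn space \cite{Pestov}. Amenability is the easy part in such examples, because an increasing union of compact subgroups is dense. The fixed point is then obtained from a concentration inequality or from a Ramsey theorem. Melleray and Tsankov \cite{MT} gave a general version of the concentration argument, which combines an extension property with an $\ell_1$-type condition on the underlying structure.

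Two problems measure the gap between these notions. Glasner, Tsirelson and Weiss \cite{GTW} asked which near-actions of a Polish group can be realized by genuine Borel actions, and showed that for a L\'evy group only the trivial ones can. Groups with no non-trivial Borel probability preserving action are called whirly; see \cite{GW,HS}. Angel, Kechris and Lyons \cite{AKL} asked whether an amenable Polish group with metrizable universal minimal flow is uniquely ergodic, that is, whether each of its minimal flows has only one invariant probability measure. Melleray \cite{Melleray} has recently given a negative answer. His groups are not Roelcke precompact. Roelcke precompact Polish groups are exactly the automorphism groups of separably categorical structures \cite{BT}, and to our knowledge both problems are open for them. For unique ergodicity results on discrete structures, see \cite{AKL,JT}.

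We solve the two problems for two classes of Roelcke precompact groups. The main class consists of minimal, topologically simple groups with a dense increasing union of compact subgroups. We show that such a group is compact, non-archimedean, or whirly and extremely amenable (Theorem \ref{trichotomy}). In particular, if it is connected and not compact, it is extremely amenable. We know of no earlier result which deduces extreme amenability from qualitative assumptions of this kind. The second class consists of groups with a bi-invariant length metric, for which neither simplicity nor minimality is needed (Theorem \ref{length}). We do not settle either problem for all Roelcke precompact groups, and Section \ref{examples} says what is left.

The proof plays two norms against each other. On the orbit of a continuous function, the $L^2$ norm controls the uniform norm. On the other hand, inserting a conditional expectation between $n$ consecutive steps of size $1/n$ costs only $O(1/n)$ in squared $L^2$ norm, and it can only enlarge the support of the associated coupling. The $L^2$ computation is that of the quantum Zeno effect \cite{MS}. The number of steps is chosen as an escape time, as in the solution of Hilbert's fifth problem \cite{Tao}. The use of semigroups of operators to study minimal groups goes back to \cite{U98}; see also \cite{Glasner,BT}.

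Section \ref{markov} collects facts on Markov operators, and Section \ref{chains} contains the main estimate. We apply it to length metrics in Section \ref{seclength} and to minimal simple groups in Section \ref{simple}. The last section is devoted to examples.

\section{Roelcke precompact groups and Markov operators}\label{markov}

\subsection{Roelcke precompact groups}

In the whole paper, a neighbourhood in a group means a neighbourhood of the identity.

\begin{defi}
A Polish group $G$ is Roelcke precompact if, for every neighbourhood $W$, there is a finite set $F$ such that $G=WFW$.
\end{defi}

We shall use two known theorems. Let $\widehat G_L$ be the completion of $G$ for a compatible left-invariant metric.

\begin{theo}\cite[Theorem 2.4]{BT}\label{oligo}
If $G$ is Roelcke precompact then, for every $n$, the metric space of orbit closures of the diagonal left action of $G$ on $\widehat G_L^{\,n}$ is compact.
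\end{theo}

\begin{theo}\cite[Theorem 2.6.6]{BK}\label{model}
Every Borel action of a Polish group on a standard Borel space embeds, as an invariant Borel subset, in a metrizable flow.
\end{theo}

A \emph{spatial action} is a Borel action on a standard Borel space which preserves a probability measure. It is trivial if almost every point is fixed. By Theorem \ref{model}, and after restriction to the support of the measure, the study of spatial actions reduces to the following objects.

\begin{defi}
A measured flow is a metrizable flow $X$ together with an invariant probability measure $\mu$ of full support.
\end{defi}

If $G$ is amenable, every metrizable minimal flow becomes a measured flow for any invariant probability measure. Moreover, since $G$ is separable, every continuous function on a flow comes from a metrizable factor. Hence an amenable Polish group whose measured flows are all trivial is extremely amenable.

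\begin{lem}\label{compact}
Let $L$ be a Roelcke precompact Polish group. Suppose that $L$ contains an increasing sequence $(\Lambda_m)$ of compact, conjugation invariant subsets with dense union. Then $L$ is compact.
\end{lem}

Proof. Let $W$ be a symmetric open neighbourhood and write $L=WFW$ with $F$ finite. For large $m$ we have $F\subset\Lambda_mW$. Since $W\Lambda_m=\Lambda_mW$, we get $L=\Lambda_mW^3$. So finitely many left translates of $W^4$ cover $L$. A precompact Polish group is compact. $\Box$

\subsection{The semigroup of a measured flow}

From now on, $G$ is a Roelcke precompact Polish group and $(X,\mu)$ is a measured flow. Let $H$ be the real Hilbert space $L^2(X,\mu)$, with norm $\|\cdot\|$. The group acts on $H$ by $gf=f\circ g^{-1}$. This defines a continuous homomorphism $\pi$ from $G$ to the orthogonal group $O(H)$, and we often write $g$ for $\pi(g)$. We denote by $\overline G$ the closure of $\pi(G)$ in $O(H)$. It is a Roelcke precompact Polish group.

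Let $S$ be the closure of $\pi(G)$ in the weak operator topology. This is a compact metrizable space. It is stable under adjoints and, because multiplication is separately continuous, under products. Its elements are Markov operators: they are contractions, they preserve non-negativity, and $s\one=s^*\one=\one$. Recall that the weak and strong topologies agree on $O(H)$, so $S\cap O(H)=\overline G$.

To each $s\in S$ corresponds a probability measure $\lambda_s$ on $X\times X$, with both marginals equal to $\mu$, such that
$$\int f(x)h(y)\,\lambda_s(dx,dy)=\ip{sf}{h}\qquad (f,h\in H).$$
For $g\in G$ it is the law of $(g^{-1}y,y)$, and in general it is obtained as a weak limit. The map $s\mapsto\lambda_s$ is continuous. For $f\in C(X)$ we set
\begin{align*}
E_f(s)&=\int (f(x)-f(y))^2\,\lambda_s(dx,dy)=2\big(\|f\|^2-\ip{sf}{f}\big),\\
D_f(s)&=\max\{|f(x)-f(y)|:\ (x,y)\in\supp\lambda_s\}.
\end{align*}
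Thus $E_f(g)=\|gf-f\|^2$ and $D_f(g)=\|gf-f\|_\infty$. The inequality $E_f\le D_f^2$ is obvious, and it has the following converse.

\begin{lem}\label{norms}
For all $f\in C(X)$ and $\gamma>0$, there exists $\delta>0$ such that every $s\in S$ with $E_f(s)<\delta$ satisfies $D_f(s)\le\gamma$.
\end{lem}

Proof. Set $\alpha=\gamma/6$. Choose a symmetric neighbourhood $W$ such that $\|wf-f\|_\infty\le\alpha$ for $w\in W$, and a finite set $F$ with $G=WFW$. For $h\in F$, let $O_h$ be the open set $\{|hf-f|>4\alpha\}$. Choose $\delta>0$ smaller than $4\alpha^2\mu(O_h)$ for all $h\in F$ such that $O_h\ne\emptyset$. This is possible because $\mu$ has full support.

If $g=whw'$ with $w,w'\in W$ and $h\in F$, then
$$\|w^{-1}(gf-f)-(hf-f)\|_\infty\le2\alpha .$$
Suppose that $D_f(g)>\gamma$. Then $O_h$ is not empty, and $|w^{-1}(gf-f)|>2\alpha$ on $O_h$. Hence $E_f(g)>\delta$.

Now let $s\in S$ satisfy $E_f(s)<\delta$, and let $g_i\to s$ weakly. For large $i$ we have $E_f(g_i)<\delta$, so $\lambda_{g_i}$ is carried by the closed set $\{|f(x)-f(y)|\le\gamma\}$. The same is then true of $\lambda_s$. $\Box$

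\begin{lem}\label{insert}
Let $a,b,P\in S$, where $P$ is an orthogonal projection. Then $\supp\lambda_{ab}\subset\supp\lambda_{aPb}$.
\end{lem}

Proof. Let $u\ge0$ be in $H$, and set $u'=u\one_{\{Pu=0\}}$. Since $0\le Pu'\le Pu$, we have $\|Pu'\|^2=\ip{Pu'}{u'}=0$, so $\int u'\,d\mu=\int Pu'\,d\mu=0$. Therefore $\{u>0\}\subset\{Pu>0\}$ up to a null set.

Apply this to $u=b\one_A$, where $A$ and $B$ are open. If $\lambda_{aPb}(A\times B)=\ip{Pu}{a^*\one_B}$ vanishes, so does $\ip{u}{a^*\one_B}=\lambda_{ab}(A\times B)$. $\Box$

\subsection{Two compactness lemmas}

\begin{lem}\label{joint}
Let $(h^i_0,\dots,h^i_n)_{i\ge1}$ be a sequence in $G^{n+1}$. Along a subsequence, there are $a_i\in G$ such that, for each $j$, $\pi(a_ih^i_j)$ converges strongly to an isometry $\xi_j\in S$. In particular, $(h^i_j)^{-1}h^i_l$ converges weakly to $\xi_j^*\xi_l$.
\end{lem}

Proof. Theorem \ref{oligo} gives a subsequence and elements $a_i$ such that each sequence $(a_ih^i_j)_i$ converges in $\widehat G_L$. Since $\|a\chi-b\chi\|=\|b^{-1}a\chi-\chi\|$ for $a,b\in G$ and $\chi\in H$, the corresponding operators are strongly Cauchy. $\Box$

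\medskip

A family of vectors $(\psi_m)$ is called equicontinuous if $\sup_m\|g\psi_m-\psi_m\|\to0$ as $g\to1$.

\begin{lem}\label{uniform}
Let $(\psi_m)$ be an equicontinuous sequence which converges weakly to $\psi$. Then, for every $\varphi\in H$,
$$\sup_{s\in S}|\ip{s\varphi}{\psi_m-\psi}|\longrightarrow0 .$$
\end{lem}

Proof. The vectors $\chi_m=\psi_m-\psi$ are bounded by some constant $C$, and are equicontinuous. Given $\varepsilon>0$, choose a symmetric neighbourhood $W$ which moves $\varphi$ and all the $\chi_m$ by at most $\varepsilon$. Write $G=WFW$ with $F$ finite. For $g\in WhW$,
$$|\ip{g\varphi}{\chi_m}-\ip{h\varphi}{\chi_m}|\le(C+\|\varphi\|)\varepsilon .$$
As $\ip{h\varphi}{\chi_m}\to0$ for each $h\in F$, the convergence is uniform on $G$, hence on $S$. $\Box$

\section{Chains of uniformly small elements}\label{chains}

\subsection{Regular scales}

Let $U\subset G$ be a symmetric set containing $1$, not necessarily a neighbourhood. For a non-empty finite set $F\subset G$ and $n\ge1$, define
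$$U[F]=\bigcap_{g\in F}gUg^{-1},\qquad \Sigma(U,n)=\bigcap_F\overline{\pi(U[F]^n)},$$
where the closures are taken in $S$. One can think of $\Sigma(U,n)$ as the set of operators reached in $n$ steps, each of which has all its conjugates in $U$.

The set $\Sigma(U,n)$ is compact, contains the identity $I$, increases with $n$ and is stable under adjoints. It is invariant under conjugation by $G$, because $gU[F]g^{-1}=U[gF]$. Separate continuity of the product gives
\begin{equation}\label{add}
\Sigma(U,n)\,\Sigma(U,m)\subset\Sigma(U,n+m).
\end{equation}
Finally, the intersection over $F$ is directed. So, for every open set $\Ocal\subset S$,
\begin{equation}\label{finiteF}
\Sigma(U,n)\subset\Ocal\quad\Longrightarrow\quad\pi(U[F]^n)\subset\Ocal\ \mbox{ for some finite }F.
\end{equation}

\begin{defi}
A regular scale is a sequence $(U_k,n_k)$, where each $U_k$ is a symmetric set containing $1$ and the integers $n_k$ tend to infinity, with the following property. For every neighbourhood $W$ there is an integer $K$ such that, for all large $k$,
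$$U_k[F]^{\lfloor n_k/K\rfloor}\subset W\quad\mbox{for some finite set }F .$$
\end{defi}

Here is the estimate on which the paper rests.

\begin{theo}\label{zeno}
Let $(U_k,n_k)$ be a regular scale. Set $\Sigma_k=\Sigma(U_k,n_k)$ and
$$\Lambda=\bigcap_{m\ge1}\ \overline{\bigcup_{k\ge m}\Sigma_k}\ \subset S .$$
Then every element of $\Lambda$ is an orthogonal operator. Consequently $\Lambda$ is a compact, symmetric, conjugation invariant subset of $\overline G$.
\end{theo}

We first show that the elements of $\Sigma_k$ almost preserve the norm of a given function. The norm is not weakly continuous, so a second argument is needed to pass to the limit.

\subsection{Insertion of conditional expectations}

\begin{prop}\label{loss}
For every $f\in C(X)$, the quantity
$$\beta_k(f)=\sup_{s\in\Sigma_k}\big(\|f\|^2-\|sf\|^2\big)$$
tends to $0$ as $k\to\infty$.
\end{prop}

Proof. We may assume that $\|f\|_\infty\le1$. Fix $\gamma>0$, let $\delta$ be given by Lemma \ref{norms}, and choose $\varepsilon>0$ with $8\varepsilon^2<\delta$. Let $W$ be a neighbourhood such that $\|wf-f\|_\infty\le\varepsilon$ for $w\in W$, and let $K$ be the associated integer. Take $k$ large and write
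$$U=U_k,\qquad n=n_k,\qquad m=\lfloor n/K\rfloor,\qquad \eta=2/m .$$
Since $n_k\to\infty$, we may assume that $n\eta^2\le\varepsilon^2$. By regularity, there is a finite set $F_0$ such that $V=U[F_0]$ satisfies $V^m\subset W$.

\medskip

We begin by regularizing $f$. With the convention $V^0=\{1\}$, set
$$f_0(x)=\inf\{(vf)(x)+j\eta:\ j\ge0,\ v\in V^j\}.$$
This function is upper semicontinuous, hence Borel. The terms with $j\le m$ are at least $f(x)-\varepsilon$, and the others are at least $1$. So $f-\varepsilon\le f_0\le f$. For $v\in V$ we have $vf_0\ge f_0-\eta$, and the symmetry of $V$ gives $|vf_0-f_0|\le\eta$. By conjugation,
\begin{equation}\label{lip}
\|vgf_0-gf_0\|\le\eta\qquad\mbox{for all }g\in G\mbox{ and }v\in U[gF_0].
\end{equation}

Next, fix $s\in\Sigma(U,n)$. Let $(g_l)$ be a dense sequence in $G$ and $F_i=g_1F_0\cup\dots\cup g_iF_0$. We can choose $v^i_1,\dots,v^i_n\in U[F_i]$ so that $v^i_1\cdots v^i_n\to s$ weakly. Apply Lemma \ref{joint} to $h^i_0=1$ and $h^i_j=v^i_1\cdots v^i_j$. We obtain isometries $\xi_0,\dots,\xi_n\in S$ with $s=\xi_0^*\xi_n$. By (\ref{lip}), for every $l$ and $1\le j\le n$,
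$$\|(\xi_j-\xi_{j-1})g_lf_0\|=\lim_i\|v^i_jg_lf_0-g_lf_0\|\le\eta .$$
The set of vectors $w$ with $\|(\xi_j-\xi_{j-1})w\|\le\eta$ is weakly closed. Therefore
\begin{equation}\label{close}
\|(\xi_j-\xi_{j-1})w\|\le\eta\qquad\mbox{for all }w\in Sf_0 .
\end{equation}

Let $P_j=\xi_j\xi_j^*$ be the orthogonal projection on the range of $\xi_j$. It belongs to $S$. Define
$$t_j=\xi_{j-1}^*\xi_j,\qquad t=t_1\cdots t_n=\xi_0^*P_1\cdots P_{n-1}\xi_n .$$
For $w\in Sf_0$, Pythagoras' theorem and (\ref{close}) give
$$\|w\|^2-\|t_jw\|^2=\|(I-P_{j-1})\xi_jw\|^2=\|(I-P_{j-1})(\xi_j-\xi_{j-1})w\|^2\le\eta^2 .$$
The set $Sf_0$ is stable under each $t_j$, so we may add these inequalities:
$$\|f_0\|^2-\|tf_0\|^2\le n\eta^2\le\varepsilon^2 .$$
The function $p(\chi)=(\|\chi\|^2-\|t\chi\|^2)^{1/2}=\|(I-t^*t)^{1/2}\chi\|$ is a seminorm bounded by $\|\chi\|$. Hence $p(f)\le2\varepsilon$, and
$$E_f(t^*t)=2p(f)^2\le8\varepsilon^2<\delta .$$
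Lemma \ref{norms} yields $D_f(t^*t)\le\gamma$.

\medskip

It remains to come back to $s$. We have
$$t^*t=\xi_n^*P_{n-1}\cdots P_1P_0P_1\cdots P_{n-1}\xi_n,\qquad s^*s=\xi_n^*P_0\xi_n .$$
The second operator is obtained from the first by deleting projections. Lemma \ref{insert}, applied to one projection at a time, shows that $\supp\lambda_{s^*s}\subset\supp\lambda_{t^*t}$. Thus
$$2\big(\|f\|^2-\|sf\|^2\big)=E_f(s^*s)\le D_f(s^*s)^2\le\gamma^2 .$$
This holds for all large $k$ and all $s\in\Sigma_k$. $\Box$

\subsection{Passage to the limit}

Proof of Theorem \ref{zeno}. Let $\rho\in\Lambda$. It is the weak limit of operators $s_i\in\Sigma_{k_i}$ with $k_i\to\infty$. Fix $f\in C(X)$ and $\varepsilon>0$.

When $g$ tends weakly to $s_i$, the quantity $\|gf-s_if\|^2$ tends to $\|f\|^2-\|s_if\|^2$. By Proposition \ref{loss}, we can therefore choose $g_i\in G$ such that $\|g_if-s_if\|\to0$.

Let $W$ be a symmetric neighbourhood such that $\|wf-f\|\le\varepsilon$ for $w\in W^2$. After extraction, all the $g_i$ belong to one set $WhW$. Fix $l$ so large that $\beta_{k_l}(f)\le\varepsilon^2$ and $\|g_if-s_if\|\le\varepsilon$ for $i\ge l$. Write $g_i=w_ig_lw_i'$ with $w_i,w_i'\in W^2$, and set
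$$r_i=w_is_lw_i^{-1}\in\Sigma_{k_l}.$$
For $i\ge l$, any two consecutive vectors in the list
$$r_if,\qquad w_is_lf,\qquad w_ig_lf,\qquad g_if,\qquad s_if$$
are at distance at most $\varepsilon$. Let $r\in\Sigma_{k_l}$ be a weak cluster point of $(r_i)$. By weak lower semicontinuity of the norm, $\|rf-\rho f\|\le4\varepsilon$. The choice of $l$ gives $\|rf\|\ge\|f\|-\varepsilon$, so $\|\rho f\|\ge\|f\|-5\varepsilon$.

Since $\varepsilon$ and $f$ are arbitrary, $\rho$ is an isometry. The same applies to $\rho^*\in\Lambda$, so $\rho$ is orthogonal. Thus $\Lambda$ is a compact subset of $S\cap O(H)=\overline G$. It is symmetric and invariant under conjugation by $\pi(G)$, hence by $\overline G$. $\Box$

\section{Groups with a bi-invariant length metric}\label{seclength}

\begin{defi}
We say that $G$ is uniformly rectifiable if it carries a bi-invariant metric $\partial$, with values in $[0,\infty]$, such that:
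\begin{itemize}
\item every neighbourhood contains a $\partial$-ball centred at $1$;
\item the subgroup $G_0=\{g:\partial(g,1)<\infty\}$ is dense in $G$;
\item on $G_0$, the distance $\partial$ is the infimum of the $\partial$-lengths of paths.
\end{itemize}
\end{defi}

The metric $\partial$ need not be compatible with the topology, nor separable. Bi-invariant metrics which refine a Polish topology are studied in \cite{BBM}.

\begin{theo}\label{length}
Let $G$ be a uniformly rectifiable, Roelcke precompact Polish group. Then every measured flow of $G$ is equicontinuous. If $G$ is amenable, then its universal minimal flow is its Bohr compactification. In that case $G$ is uniquely ergodic, and it is extremely amenable if and only if it has no non-trivial continuous homomorphism to a compact group.
\end{theo}

Proof. Let $(X,\mu)$ be a measured flow and $R$ a positive integer. Set
$$U_k=\{g:\partial(g,1)\le1/k\},\qquad n_k=Rk .$$
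The set $U_k$ is conjugation invariant, so $U_k[F]=U_k$. Since $U_k^{\lfloor n_k/K\rfloor}$ lies in the closed $\partial$-ball of radius $R/K$, the scale is regular.

By subdividing a path, we see that $B_R=\{g:\partial(g,1)<R\}$ is contained in $U_k^{n_k}$ for every $k$. By Theorem \ref{zeno}, the closure of $\pi(B_R)$ in $\overline G$ is compact. These closures are conjugation invariant and have dense union, so $\overline G$ is compact by Lemma \ref{compact}. The orbit of each $f\in C(X)$ is thus precompact in $H$. By Lemma \ref{norms} it is precompact in $C(X)$, which means that the flow is equicontinuous.

Suppose that $G$ is amenable. Then every continuous function on a minimal flow comes from a measured flow, and so has a precompact orbit. Every minimal flow is therefore equicontinuous, that is, a factor of the Bohr compactification. It is a homogeneous space of a compact group in which the image of $G$ is dense, so it has a unique invariant probability measure. $\Box$

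\section{Minimal simple groups}\label{simple}

A Hausdorff group is \emph{minimal} if it has no strictly coarser Hausdorff group topology. It is \emph{topologically simple} if it has no closed normal subgroup other than $\{1\}$ and itself. When both properties hold we call it \emph{minimal simple}. Every non-trivial continuous homomorphism from such a group to a Hausdorff group is a topological embedding.

This is a large class. Uspenskij \cite{U08} proved that every topological group embeds in a Roelcke precompact minimal simple group. Ben Yaacov and Tsankov \cite{BT} proved that the automorphism group of a stable, separably categorical structure is always minimal.

\subsection{Non-expansive groups}

\begin{defi}
The group $G$ is expansive if it has a neighbourhood $U$ such that every neighbourhood contains $U[F]$ for some finite set $F$.
\end{defi}

A group with non-trivial conjugacy classes in every neighbourhood is not expansive. In other words, it is enough that the uniform metric of \cite{BBM,BY} be non-discrete.

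\begin{theo}\label{main}
Let $G$ be a Roelcke precompact, minimal simple Polish group which is neither compact nor expansive. Then every spatial action of $G$ is trivial. If $G$ is amenable, it is extremely amenable.
\end{theo}

No length metric is given here, so we have to build a regular scale. Until the end of the proof, $G$ is Roelcke precompact and minimal simple, and $(X,\mu)$ is a measured flow on which $G$ acts non-trivially. Then $\pi$ is a topological embedding. Its image is a Polish subgroup of $O(H)$, hence closed, so $\overline G=\pi(G)$.

Fix a unit vector $\varphi$ orthogonal to the invariant vectors. For $\psi\in H$, let $H_\psi$ be the closed linear span of $G\psi$. It is stable under $S$.

\begin{lem}\label{faithful}
Let $\psi\in H_\varphi$ be non-zero. If $s\in S$ fixes $g\psi$ for every $g\in G$, then $s=I$.
\end{lem}

Proof. The vector $\psi$ is not invariant, so the representation of $G$ on $H_\psi$ is a topological embedding. Let $g_i\to s$ weakly. On $H_\psi$, the operators $g_i$ converge to the identity weakly, hence strongly. Thus $g_i\to1$ in $G$, and $s=I$. $\Box$

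\medskip

The next lemma is a quantitative form of the absence of small normal subgroups. Its proof starts from the minimal norm argument of Alaoglu and Birkhoff \cite{AB}.

\begin{lem}\label{escape}
For every open set $\Ocal\subset S$ containing $I$, there is an integer $m\ge1$ with the following property. Let $\Sigma\subset S$ contain $I$ and be stable under adjoints and under conjugation by $G$. If $\ip{w\varphi}{\varphi}\ge1/2$ for all $w\in\Sigma^m$, then $\Sigma\subset\Ocal$.
\end{lem}

Proof. Otherwise there is, for each $m$, such a set $\Sigma_{(m)}$ containing an element $s_m\notin\Ocal$. Fix $m$ for the moment. For $\chi\in H$ and $0\le j\le m$, let $C_j(\chi)$ be the closed convex hull of $\Sigma_{(m)}^j\chi$, with $C_0(\chi)=\{\chi\}$. Let $r_j$ be the smallest norm of an element of $C_j(\varphi)$. We have
$$1=r_0\ge r_1\ge\dots\ge r_m\ge1/2 ,$$
so there is $j<m$ with $r_j^2-r_{j+1}^2\le1/m$. Let $\psi_m$ be the element of smallest norm of $C_j(\varphi)$. It lies in $H_\varphi$, and $\ip{\psi_m}{\varphi}\ge1/2$.

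For $w\in\Sigma_{(m)}$, the vectors $\psi_m$ and $w\psi_m$ belong to $C_{j+1}(\varphi)$ and have norm at most $r_j$. The parallelogram identity gives
\begin{equation}\label{almost}
\|w\psi_m-\psi_m\|^2\le4(r_j^2-r_{j+1}^2)\le4/m .
\end{equation}

Let us check that the sequence $(\psi_m)$ is equicontinuous. Take $g\in G$ and set $\theta=\|g\varphi-\varphi\|$. By conjugation invariance, $g\psi_m\in C_j(g\varphi)$. The elements of $S$ are contractions and $C_j(\varphi)$ is weakly compact, so there is $q\in C_j(\varphi)$ with $\|q-g\psi_m\|\le\theta$. As $\psi_m$ minimizes the norm on this convex set,
$$\|q-\psi_m\|^2\le\|q\|^2-\|\psi_m\|^2\le(r_j+\theta)^2-r_j^2\le2\theta+\theta^2 .$$
Hence $\|g\psi_m-\psi_m\|\le\theta+\sqrt{2\theta+\theta^2}$, uniformly in $m$.

Along a subsequence, $s_m\to s\ne I$ and $\psi_m\to\psi$ weakly, where $\psi\in H_\varphi$ and $\ip{\psi}{\varphi}\ge1/2$. Fix $g,h\in G$ and set $w_m=h^{-1}s_mh$, $w=h^{-1}sh$. Applying (\ref{almost}) to $w_m^*$, we get
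$$\ip{w_mg\varphi}{\psi_m}-\ip{g\varphi}{\psi_m}\longrightarrow0 .$$
By Lemma \ref{uniform}, we may replace $\psi_m$ by $\psi$ in both terms. So $\ip{wg\varphi}{\psi}=\ip{g\varphi}{\psi}$ for all $g$. The vector $w^*\psi-\psi$ belongs to $H_\varphi$ and is orthogonal to it, hence is zero. Thus $s^*h\psi=h\psi$ for all $h\in G$. Lemma \ref{faithful} gives $s=I$, a contradiction. $\Box$

\medskip

Proof of Theorem \ref{main}. Suppose that $G$ has a non-trivial measured flow and is not expansive. We show that $G$ is compact. Let $(U_k)$ be a decreasing base of symmetric neighbourhoods. Since $\pi$ is an embedding, every neighbourhood $W$ contains $\pi^{-1}(\Ocal)$ for some open set $\Ocal\subset S$ containing $I$.

First, $\Sigma(U_k,1)\ne\{I\}$. Indeed, otherwise (\ref{finiteF}) would show that every $W$ contains some $U_k[F]$, and $G$ would be expansive. By Lemma \ref{escape} and (\ref{add}), the integer
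$$n_k=\min\{n\ge1:\ \ip{s\varphi}{\varphi}<1/2\mbox{ for some }s\in\Sigma(U_k,n)\}$$
is therefore finite. For fixed $n$ and large $k$, we have $\ip{g\varphi}{\varphi}\ge1/2$ for all $g\in U_k^n$. So $n_k\to\infty$.

We claim that $(U_k,n_k)$ is a regular scale. Given $W$, choose $\Ocal$ as above, let $m$ be given by Lemma \ref{escape}, and set $K=m+1$. For large $k$, the integer $l=\lfloor n_k/K\rfloor$ is positive and $ml<n_k$. By (\ref{add}) and the definition of $n_k$, the lemma applies to $\Sigma(U_k,l)$. This set is thus contained in $\Ocal$, and (\ref{finiteF}) gives a finite set $F$ with $U_k[F]^l\subset W$.

By Theorem \ref{zeno}, the associated set $\Lambda$ is a compact, symmetric, conjugation invariant subset of $\pi(G)$ containing $I$. By the definition of $n_k$, it also contains an element $\rho$ with $\ip{\rho\varphi}{\varphi}\le1/2$. So $\bigcup_m\Lambda^m$ is a non-trivial normal subgroup of $\pi(G)$, and it is dense by simplicity. Lemma \ref{compact} shows that $G$ is compact.

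Under the assumptions of the theorem, all measured flows are therefore trivial. Both assertions follow from the remarks after Theorem \ref{model}. $\Box$

\subsection{Compactly approximable groups}

A Polish group is \emph{compactly approximable} if it contains an increasing sequence of compact subgroups with dense union. Such a group is amenable. It is \emph{non-archimedean} if its open subgroups form a base of neighbourhoods.

\begin{theo}\label{trichotomy}
Let $G$ be a Roelcke precompact, minimal simple, compactly approximable Polish group. Then at least one of the following holds:
\begin{itemize}
\item $G$ is compact;
\item $G$ is non-archimedean;
\item every spatial action of $G$ is trivial, and $G$ is extremely amenable.
\end{itemize}
\end{theo}

This follows at once from Theorem \ref{main} and the next proposition.

\begin{prop}\label{nonarch}
An expansive, compactly approximable Polish group is non-archimedean.
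\end{prop}

Proof. Let $U$ witness expansiveness and let $W_0$ be any neighbourhood. Choose symmetric neighbourhoods $V$ and $W$ with $V\subset W_0$, $V^3\subset U$ and $W^2\subset V$. Choose a finite set $F$ with $U[F]\subset W$. There is a compact subgroup $L$ which meets $gV$ for every $g\in F$. Set
$$N=\bigcap_{a\in L}aVa^{-1}.$$
This set is symmetric and normalized by $L$. It is a neighbourhood because $L$ is compact.

If $a\in gV$, then $aVa^{-1}\subset gUg^{-1}$. Hence $N\subset U[F]\subset W$, and $N^2\subset V$. Since $N^2$ is normalized by $L$, it follows that $N^2\subset N$. So $N$ is an open subgroup contained in $W_0$. $\Box$

\begin{cor}
Let $G$ be a Roelcke precompact, minimal simple Polish group. Suppose that $G$ is amenable and not expansive, or that it is compactly approximable and not non-archimedean. Then $G$ is uniquely ergodic, and its universal minimal flow is either a point or $G$ itself.
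\end{cor}

Proof. By Theorems \ref{main} and \ref{trichotomy}, $G$ is extremely amenable or compact. The minimal flows of a compact group are its homogeneous spaces, and each has a unique invariant probability measure. $\Box$

\section{Some examples}\label{examples}

The three extreme amenability statements below are known. We list them to show that the assumptions of our theorems hold in the basic cases, and that no concentration inequality is needed.

\begin{itemize}
\item The unitary group of $\ell^2$, with the strong topology, is Roelcke precompact \cite{U98}. It is uniformly rectifiable for the length metric induced by the operator norm. The union of the groups $SU(n)$ is dense, so the group is amenable. A finite dimensional representation is trivial on $SU(n)$ for large $n$, so the Bohr compactification is trivial. Theorem \ref{length} gives the theorem of Gromov and Milman.

\item The automorphism group of a standard probability space is Roelcke precompact and minimal \cite{Glasner}, and simple \cite{Fathi}. The finite groups of permutations of dyadic intervals have dense union. The group contains a circle and is not compact, so Theorem \ref{trichotomy} gives the theorem of Giordano and Pestov.

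\item The isometry group of the Urysohn space of diameter $1$ is Roelcke precompact and minimal simple, and contains every Polish group \cite{U08}. It is compactly approximable as a consequence of the extension theorem for partial isometries \cite{Solecki}. Theorem \ref{trichotomy} shows that it is extremely amenable.
\end{itemize}

The first two alternatives of Theorem \ref{trichotomy} cannot be omitted, as is shown by $SO(3)$ and by the group of all permutations of the integers. In Proposition \ref{nonarch}, compact approximability cannot be replaced by amenability. Indeed, the group of increasing homeomorphisms of $[0,1]$ is connected and amenable, and it is expansive with $U=\{g:|g(1/2)-1/2|<1/4\}$.

Two questions remain open. We do not know whether every connected, amenable, Roelcke precompact Polish group has its Bohr compactification as universal minimal flow. Our method requires a regular scale, and we can produce one only under the assumptions of Sections \ref{seclength} and \ref{simple}. It also gives no information on non-archimedean groups, so the unique ergodicity problem for automorphism groups of countably categorical discrete structures is not settled here.

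\begin{thebibliography}{99}

\bibitem{AB} L.~Alaoglu and G.~Birkhoff. General ergodic theorems. {\em Ann. of Math.}, 41:293--309, 1940.

\bibitem{AKL} O.~Angel, A.~S. Kechris and R.~Lyons. Random orderings and unique ergodicity of automorphism groups. {\em J. Eur. Math. Soc.}, 16:2059--2095, 2014.

\bibitem{BK} H.~Becker and A.~S. Kechris. {\em The descriptive set theory of Polish group actions}. Cambridge University Press, 1996.

\bibitem{BY} I.~Ben Yaacov. On a Roelcke-precompact Polish group that cannot act transitively on a complete metric space. arXiv:1510.00238.

\bibitem{BBM} I.~Ben Yaacov, A.~Berenstein and J.~Melleray. Polish topometric groups. {\em Trans. Amer. Math. Soc.}, 365:3877--3897, 2013.

\bibitem{BT} I.~Ben Yaacov and T.~Tsankov. Weakly almost periodic functions, model-theoretic stability, and minimality of topological groups. {\em Trans. Amer. Math. Soc.}, 368:8267--8294, 2016.

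\bibitem{Fathi} A.~Fathi. Le groupe des transformations de $[0,1]$ qui pr\'eservent la mesure de Lebesgue est un groupe simple. {\em Israel J. Math.}, 29:302--308, 1978.

\bibitem{GP} T.~Giordano and V.~Pestov. Some extremely amenable groups. {\em C. R. Math. Acad. Sci. Paris}, 334:273--278, 2002.

\bibitem{Glasner} E.~Glasner. The group $\Aut(\mu)$ is Roelcke precompact. {\em Canad. Math. Bull.}, 55:297--302, 2012.

\bibitem{GTW} E.~Glasner, B.~Tsirelson and B.~Weiss. The automorphism group of the Gaussian measure cannot act pointwise. {\em Israel J. Math.}, 148:305--329, 2005.

\bibitem{GW} E.~Glasner and B.~Weiss. Spatial and non-spatial actions of Polish groups. {\em Ergodic Theory Dynam. Systems}, 25:1521--1538, 2005.

\bibitem{GM} M.~Gromov and V.~D. Milman. A topological application of the isoperimetric inequality. {\em Amer. J. Math.}, 105:843--854, 1983.

\bibitem{HS} Y.~H\"oll and F.~M. Schneider. Whirliness beyond amenability. arXiv:2608.11662, 2026.

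\bibitem{JT} C.~Jahel and T.~Tsankov. Invariant measures on products and on the space of linear orders. {\em J. \'Ec. polytech. Math.}, 9:155--176, 2022.

\bibitem{Melleray} J.~Melleray. A negative answer to the unique ergodicity problem. arXiv:2612.37133, 2026.

\bibitem{MT} J.~Melleray and T.~Tsankov. Extremely amenable groups via continuous logic. arXiv:1404.4590, 2014.

\bibitem{MS} B.~Misra and E.~C.~G. Sudarshan. The Zeno's paradox in quantum theory. {\em J. Math. Phys.}, 18:756--763, 1977.

\bibitem{Pestov} V.~Pestov. Ramsey--Milman phenomenon, Urysohn metric spaces, and extremely amenable groups. {\em Israel J. Math.}, 127:317--357, 2002.

\bibitem{Solecki} S.~Solecki. Extending partial isometries. {\em Israel J. Math.}, 150:315--331, 2005.

\bibitem{Tao} T.~Tao. {\em Hilbert's fifth problem and related topics}. American Mathematical Society, 2014.

\bibitem{U98} V.~V. Uspenskij. The Roelcke compactification of unitary groups. In {\em Abelian groups, module theory, and topology}, pages 411--419. Dekker, 1998.

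\bibitem{U08} V.~V. Uspenskij. On subgroups of minimal topological groups. {\em Topology Appl.}, 155:1580--1606, 2008.

\end{thebibliography}

\end{document}
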